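\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\mcF}{\mathcal F}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mcE}{\mathcal E}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcB}{\mathcal B}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcM}{\mathcal M}
\newcommand{\mcT}{\mathcal T}
\newcommand{\mcV}{\mathcal V}
\newcommand{\mcW}{\mathcal W}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\X}{\mathscr X}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
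\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textbf{#1}}\ }

\begin{document}

\title[Point defects and colloids in nematic flow]{Well-posedness and stability for nematic liquid crystal flows with colloids and moving point defects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study rigid colloidal particles moving in a three dimensional container filled with a nematic liquid crystal. The fluid obeys the Ericksen--Leslie equations with unit director, general Leslie stress and one elastic constant. The anchoring is arbitrary and rotates with the particles, so that in general it forces point defects. We prove that the coupled system is locally well posed for large data with finitely many hedgehog defects, whose positions and orientations are unknowns of the problem. Near any local minimizer of the elastic energy, possibly degenerate, solutions are global and converge to an equilibrium. For homeotropic anchoring, minimizing assemblies of colloids and defects exist and are therefore dynamically stable.
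\end{abstract}

\maketitle

\section{Introduction}

Let $\Om\subset\R^3$ be a smooth bounded domain containing $N\ge0$ rigid colloidal particles. At time $t$ the $i$-th particle occupies
\[
\mcS_i(t)=h_i(t)+\mathbb O_i(t)\mcS_i^0,\qquad h_i'=\ell_i,\qquad \mathbb O_i'=[\omega_i]\mathbb O_i .
\]
Here $\mcS_i^0$ is the closure of a smooth bounded domain with centre of mass at the origin, $\mathbb O_i\in SO(3)$, and $[\omega]x=\omega\times x$. All densities equal one. The region $\mcF(t)=\Om\setminus\bigcup_i\mcS_i(t)$ is filled with a nematic with velocity $u$ and director $d\in\mathbb S^2$, governed by the Ericksen--Leslie equations
\begin{align}
\pa_td+(u\cdot\na)d-S_d(\na u)&=\Gamma H, & H&=\Delta d+|\na d|^2d,\label{eq:d}\\
\pa_tu+(u\cdot\na)u=\dv\mathbb T,\quad \dv u&=0, & \mathbb T&=-p\,\mathbb I_3-\na d\odot\na d+\sigma .\label{eq:u}
\end{align}
We write $(\na d\odot\na d)_{kl}=\pa_kd\cdot\pa_ld$, we denote by $G^s$ the symmetric part of a matrix $G$, and $Du=(\na u)^s$. The Leslie stress $\sigma$ is defined by
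\begin{equation}\label{eq:sigma}
\sigma:G=\mcV_d(Du,G^s)-H\cdot S_d(G),\qquad G\in\R^{3\times3}.
\end{equation}
We assume that $\Gamma>0$, that the bilinear form $\mcV_d$ and the linear map $S_d:\R^{3\times3}\to d^\perp$ are polynomial in $d$, and that for some $\mu>0$
\begin{equation}\label{eq:visc}
\mcV_d(G,G)\ge\mu|G|^2\quad\text{for $|d|=1$ and all symmetric traceless $G$.}
\end{equation}
This covers all strictly dissipative Leslie coefficients satisfying Parodi's relation (see the Appendix), as well as the simplified system, in which $S_d=0$.

Let $n$ be the unit normal pointing out of the fluid, and let $m_i$ and $J_i$ be the mass and the inertia tensor of $\mcS_i(t)$. Newton's laws, including the couple exerted by the director, are
\begin{equation}\label{eq:newton}
m_i\ell_i'=-\int_{\pa\mcS_i}\mathbb Tn,\qquad
(J_i\omega_i)'=-\int_{\pa\mcS_i}\big((x-h_i)\times\mathbb Tn+d\times\pa_nd\big).
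\end{equation}
We impose no slip and strong anchoring:
\begin{gather}
u=0\ \text{ on }\pa\Om,\qquad u=\ell_i+\omega_i\times(x-h_i)\ \text{ on }\pa\mcS_i,\label{bc:u}\\
d=b\ \text{ on }\pa\Om,\qquad d(h_i+\mathbb O_iy)=\mathbb O_ib_i(y)\ \text{ for }y\in\pa\mcS_i^0,\label{bc:d}
\end{gather}
where $b,b_1,\dots,b_N$ are arbitrary smooth maps into $\mathbb S^2$.

A ball with homeotropic (normal) anchoring carries a topological charge, which in a uniformly aligned sample must be compensated by a defect. Such defects govern the self-assembly of nematic colloids \cite{PSLW,Mus}. The dynamical theory of colloids has so far not included them. Geng, Roy and Zarnescu \cite{GRZ} constructed global weak solutions for a particle in a Beris--Edwards fluid, with $Q=0$ on its surface. Strong solutions were obtained in \cite{BHR} for the $Q$-tensor model, and in \cite{BBHR} for continuous directors with Neumann conditions. Most recently, Brandt and Nguyen \cite{BN} constructed global weak solutions for a particle in the simplified Ericksen--Leslie fluid. Following Lin and Wang \cite{LW}, they require the director to lie in a hemisphere, and their anchoring data do not rotate with the body. The hemisphere condition excludes both homeotropic anchoring and topological point defects.

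Without particles, defects are allowed in the axisymmetric weak solutions of \cite{KW} and in the generalized solutions of \cite{LR}, but these results do not determine their motion. Weak solutions are not unique even for the harmonic map heat flow \cite{Cor}. Formal descriptions of the motion go back at least to \cite{PR}. In contrast, the static theory is well understood: a minimizer has finitely many singular points \cite{SU1,SU2}, and near each of them it is asymptotic to a \emph{hedgehog} $R(x-a)/|x-a|$ with $R\in O(3)$ \cite{BCL,Sim,GW}.

Our aim is to show that \eqref{eq:d}--\eqref{bc:d} is a well posed evolution on maps with exactly this type of singularity. The positions $a$ and the orientations $R$ are unknowns, and the equations hold across the defects. To our knowledge this is new also without colloids, and also for the harmonic map heat flow. The closest result we know in another setting is Behrndt's short time existence theorem for Lagrangian mean curvature flow with moving conical singularities \cite{Beh}.

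There are two main difficulties. First, when a defect moves, $\pa_td$ is of size $|x-a|^{-1}$ and does not belong to $H^1$. The Friedrichs realization of the linearized operator would therefore pin the defects. We use a different self-adjoint realization. It admits translations of the hedgehog and excludes its conformal distortions, which are the distortions that carry a net force (see \cite{BCL,GSV}). Second, the coupling with the flow is of top order at a defect, where the viscosity coefficients are also discontinuous. We use only $H^1$ regularity of the velocity, and we exploit the fact that the coupling is skew-symmetric for the quadratic form of the new realization. The equations of the defects and of the colloids then fit into one quasilinear problem in a Gelfand triple.

Section \ref{sec2} contains the definitions and the main results. In Section \ref{sec3} we analyze the linearized operator. Well-posedness is proved in Section \ref{sec4}, and the long time results in Section \ref{sec5}. The Appendix derives \eqref{eq:sigma} and the weak formulation.

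\section{Solutions with point defects: notations and the main results}\label{sec2}

A configuration $q=(h_i,\mathbb O_i)_{i\le N}$ is \emph{admissible} if the sets $\mcS_i$ are disjoint and contained in $\Om$. We assume that one exists. We extend the velocity to the particles by their rigid velocities, and set
\[
V(q)=\{\zeta\in H^1_0(\Om;\R^3):\ \dv\zeta=0,\ D\zeta=0\text{ in each }\mcS_i\}.
\]
The angular velocity of $\zeta$ in $\mcS_i$ is denoted by $\omega_i^\zeta$. Let $\mathfrak h(x)=x/|x|$.

\begin{defin}\label{def:state}
A map $d:\mcF\to\mathbb S^2$ is a \emph{hedgehog map} if there are finitely many distinct points $a_j\in\mcF$ and matrices $R_j\in O(3)$ such that
\[
g:=d-\sum_jR_j\,\mathfrak h(\cdot-a_j)\in H^2(\mcF).
\]
The state space $\X$ consists of the triples $(q,u,d)$ with $q$ admissible, $u\in V(q)$, and $d$ a hedgehog map satisfying \eqref{bc:d}. Convergence in $\X$ means convergence of $q$, of the $(a_j,R_j)$ up to labelling, of $u$ in $H^1(\Om)$, and of suitable extensions of $g$ in $H^2(\R^3)$.
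\end{defin}

The defect $a_j$ has degree $\det R_j=\pm1$. Both radial and hyperbolic hedgehogs are included. We will see in \eqref{eq:H} that $H\in L^2(\mcF)$. The elastic and total energies are
\[
\mcE=\frac12\int_{\mcF}|\na d|^2,\qquad E=\frac12\int_\Om|u|^2+\mcE .
\]
A \emph{co-moving frame} at time $t_0$ is a smooth family of diffeomorphisms $\Psi_t$ of $\overline\Om$, defined for $t$ near $t_0$, with $\Psi_{t_0}=\mathrm{id}$. It is required to be the identity near $\pa\Om$, to follow the rigid motion near each particle, and to be the translation by $a_j(t)-a_j(t_0)$ near $a_j(t_0)$.

\begin{defin}\label{def:sol}
A \emph{strong solution} on $[0,T)$ is a continuous curve $(q,u,d):[0,T)\to\X$ with the following properties for $t>0$.
\begin{enumerate}
\item The functions $q,a_j,R_j$ are smooth, and $(u,d)$ is smooth in the open fluid region away from the defects. In a co-moving frame (hence in every one), $t\mapsto(u,g)\circ\Psi_t$ is smooth with values in $H^1\times H^2$.
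\item The velocity of $\mcS_i(t)$ is $u|_{\mcS_i(t)}$, and \eqref{eq:d} holds in $L^2(\mcF(t))$.
\item For every Lipschitz $\zeta\in V(q(t))$,
\begin{equation}\label{ws:u}
\int_\Om\big(\pa_tu+(u\cdot\na)u\big)\cdot\zeta+\int_{\mcF}(\sigma-\na d\odot\na d):\na\zeta+\sum_i\omega_i^\zeta\cdot\int_{\pa\mcS_i}d\times\pa_nd=0 .
\end{equation}
\end{enumerate}
\end{defin}

The test functions in \eqref{ws:u} need not vanish at the defects, so no external force holds or drives them. We can now state the main results.

\begin{theorem}[Well-posedness]\label{thm:wp}
For every $(q_0,u_0,d_0)\in\X$ there is a unique maximal strong solution with this initial value, defined on an interval $[0,T_*)$ with $T_*>0$. The solutions form a continuous local semiflow on $\X$. If $T_*<\infty$, the solution has no accumulation point in $\X$ as $t\uparrow T_*$. Moreover,
\begin{equation}\label{energy}
E(t)+\int_0^t\!\!\int_{\mcF(s)}\big(\mcV_d(Du,Du)+\Gamma|H|^2\big)=E(0),\qquad 0\le t<T_*,
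\end{equation}
and for $t>0$ the velocities of the defects are
\begin{equation}\label{law}
a_j'=-\frac3{8\pi}\lim_{r\to0}\frac1r\int_{\pa B_r(a_j)}R_j^\top\big(\Gamma H+S_d(\na u)-(u\cdot\na)d\big).
\end{equation}
\end{theorem}

An \emph{equilibrium} is a time independent strong solution.

\begin{theorem}[Stability]\label{thm:stab}
Let $(q_*,0,d_*)$ be a local minimizer of $E$ on $\X$, and let $\mathcal U$ be a neighbourhood of it. Every solution starting sufficiently close to $(q_*,0,d_*)$ is global, stays in $\mathcal U$, and converges in $\X$ to an equilibrium as $t\to\infty$. In particular, the positions and orientations of all colloids and all defects converge.
\end{theorem}

The minimizer need not be isolated or nondegenerate. The next theorem provides minimizers, and shows that $T_*$ can be finite.

\begin{theorem}\label{thm:min}
\begin{enumerate}
\item For any admissible $q$, every minimizer of $\mcE$ in $H^1(\mcF;\mathbb S^2)$ subject to \eqref{bc:d} is a hedgehog map. In particular, if $N=0$, then $E$ attains its minimum on $\X$.
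\item Suppose that the anchoring points into the fluid, that is, $d\cdot n<0$ on $\pa\mcF$. This includes the homeotropic condition $d=-n$. Then $E$ attains its minimum on $\X$. Along every solution the distances between the particles, and from the particles to $\pa\Om$, are at least $e^{-C(1+E(0))}$. If $\overline\Om$ and the particles are diffeomorphic to balls, every state has at least $N+1$ defects.
\item If $N=0$, $\Om$ is convex, $b$ is constant and $d_0$ has a defect, then $T_*\le E(0)^2/(16\pi^2\Gamma)$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Deleting the unknowns $q$ and $u$ from the proofs gives the same results for the harmonic map heat flow $\pa_td=H$ from $\Om$ into $\mathbb S^2$.
\item Uniqueness is asserted among strong solutions. We do not continue solutions through the annihilation of defects, and we do not prove global existence for arbitrary data of finite energy.
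\end{enumerate}
\end{remark}

\section{Hedgehog maps and the linearized operator}\label{sec3}

\subsection{The stress near a defect}
Let $B$ be a ball centred at the origin, $r=|y|$, $\hat y=y/r$, and $\mcW=\{f\in H^2(B):f(0)=0\}$. The Hardy and trace inequalities give
\begin{equation}\label{hardy}
\begin{gathered}
\|f/r\|_{L^2}+\sup_r r^{-1/2}\|f\|_{L^2(\pa B_r)}\le C\|f\|_{H^1},\\
\|f\|_{H^2}\simeq\|\na^2f\|_{L^2}+\|\na f/r\|_{L^2}+\|f/r^2\|_{L^2}\quad\text{on }\mcW .
\end{gathered}
\end{equation}
Conversely, a function on $B\setminus\{0\}$ for which the last three norms are finite belongs to $\mcW$. Hence multiplication by a function $m$ with $|\na^km|\le Cr^{-k}$ for $k\le2$ is bounded on $H^1$ and on $\mcW$. This applies to smooth functions of $\hat y$, and to cut-offs at scale $\rho$, uniformly in $\rho$. If $f\in\mcW$, then $\na f$ and $f/r$ belong to $H^1\subset L^6$, and
\begin{equation}\label{small}
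\|f\|_{L^\infty(B_\rho)}+\big\||\na f|+|f|/r\big\|_{L^3(B_\rho)}\le C\rho^{1/2}\|f\|_{H^2}.
\end{equation}

Near a defect, placed at the origin, a hedgehog map has the form $d=e+k$ with $e=R\hat y$ and $k\in H^2$. Since $|R\hat y+k(0)|=1$ for all $\hat y$, we have $k\in\mcW$. As $e$ is a harmonic map,
\begin{equation}\label{eq:H}
H=\Delta k+|\na e|^2k+(2\na e:\na k+|\na k|^2)(e+k).
\end{equation}
By \eqref{hardy}, the right-hand side is a continuous polynomial in $(R,k)\in\R^{3\times3}\times\mcW$ with values in $L^2$. Also by \eqref{hardy}, the operator
\[
\mcT_d\zeta=S_d(\na\zeta)-(\zeta\cdot\na)d
\]
is bounded from $V(q)$ to $L^2(\mcF)$. Put $\Sigma=\frac12|\na d|^2\mathbb I_3-\na d\odot\na d$.

\begin{lemma}\label{lem:stress}
For every hedgehog map and every Lipschitz vector field $\zeta$,
\begin{equation}\label{stress}
\int_{\mcF}\Sigma:\na\zeta=\int_{\mcF}H\cdot(\zeta\cdot\na)d+\int_{\pa\mcF}\Sigma n\cdot\zeta .
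\end{equation}
\end{lemma}

\begin{proof}
Away from the defects, $(\dv\Sigma)_l=-H\cdot\pa_ld$. Near a defect we have $\Sigma\hat y=r^{-2}\hat y+O(|\na k|/r+|\na k|^2)$, so \eqref{hardy} yields
\begin{equation}\label{flux}
\int_{\pa B_r}\big|\Sigma\hat y-r^{-2}\hat y\big|\le Cr^{1/2}.
\end{equation}
Since $\hat y$ has mean zero on spheres, $\int_{\pa B_r}\Sigma\hat y\cdot\zeta\to0$. Integrate by parts outside small balls and let their radii tend to zero.
\end{proof}

The elastic forces and torques on the particles are described by
\[
\mcB(\zeta)=-\sum_i\int_{\pa\mcS_i}\big(\Sigma n\cdot\zeta+\omega_i^\zeta\cdot(d\times\pa_nd)\big),
\]
which depends only on the $6N$ rigid components of $\zeta$. Lipschitz fields are dense in $V(q)$, as one sees by subtracting a smooth solenoidal extension of the rigid components. By Lemma \ref{lem:stress}, equations \eqref{eq:d} and \eqref{ws:u} are thus equivalent to
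\begin{gather}
\pa_td=\Gamma H+\mcT_du,\label{sys:d}\\
\int_\Om\big(\pa_tu+(u\cdot\na)u\big)\cdot\zeta+\int_{\mcF}\mcV_d(Du,D\zeta)=\int_{\mcF}H\cdot\mcT_d\zeta+\mcB(\zeta),\qquad\zeta\in V(q).\label{sys:u}
\end{gather}

\subsection{A self-adjoint realization with mobile defects}
Fix $\mcF$, $a_j$ and $R_j$. Let $\bar d:\overline\mcF\setminus\{a_j\}\to\mathbb S^2$ be smooth and equal to $R_j\mathfrak h(\cdot-a_j)$ on balls $B^j=B_{\rho_0}(a_j)$ whose closures are disjoint and contained in $\mcF$. In $B^j$ we use polar coordinates $(r,\hat y)$ centred at $a_j$. For $0<\rho<\rho_0/4$ let $\chi_j=\chi(r/\rho)$, where $\chi$ is a fixed smooth cut-off equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $P=\mathbb I_3-\bar d\otimes\bar d$ and
\[
\bL^2=\{\psi\in L^2(\mcF;\R^3):\psi\cdot\bar d=0\},\qquad\bH^1=\bL^2\cap H^1_0,\qquad\bH^2=\bH^1\cap H^2 .
\]
Elements of $\bH^2$ vanish at the $a_j$, being continuous and orthogonal to $\bar d$. We enlarge these spaces by the infinitesimal translations and rotations of the defects:
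\begin{align*}
\bD_{1/2}&=\bH^1\oplus\operatorname{span}\{\chi_j\pa_l\bar d\},\\
\bD&=\bH^2\oplus\operatorname{span}\{\chi_j\pa_l\bar d\}\oplus\operatorname{span}\{\chi_jR_j(\theta\times\hat y):\theta\in\R^3\}.
\end{align*}
They do not depend on $\rho$. In $B^j$ we decompose $\psi\in\bL^2$ orthogonally on each sphere:
\begin{equation}\label{modes}
R_j^\top\psi=-\frac1r(\mathbb I_3-\hat y\otimes\hat y)\alpha_j(r)+\theta_j(r)\times\hat y+\psi_j^\perp,\qquad\alpha_j(r),\theta_j(r)\in\R^3 .
\end{equation}
Regard $\theta_j$ as a radial function on $B^j$. By \eqref{hardy}, the map $\psi\mapsto(\alpha_j(0),\theta_j)$ is bounded from $\bD_{1/2}$ to $\R^3\times H^1(B^j)$, and from $\bD$ to $\R^3\times H^2(B^j)$. The vectors $-\alpha_j(0)$ and $\theta_j(0)$ are the coefficients of the added modes.

\begin{proposition}\label{prop:L}
The operator $L\psi=-P(\Delta\psi+|\na\bar d|^2\psi)$, computed on $\mcF\setminus\{a_j\}$, is self-adjoint in $\bL^2$ with domain $\bD$. It is bounded below and its form domain is $\bD_{1/2}$.
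\end{proposition}

\begin{proof}
\step{Step 1: The model case.}
Let $\bar d=\hat y$ on $\R^3$. The substitution $f=r\psi$ identifies $\bL^2$ with the square integrable functions of $r\in(0,\infty)$ with values in the $L^2$ tangent fields on $\mathbb S^2$. It turns $L$ into $-\pa_r^2+r^{-2}(\Delta_{\rm H}-2)$, where $\Delta_{\rm H}$ is the Hodge Laplacian. The eigenvalues of $\Delta_{\rm H}-2$ are $\kappa=l(l+1)-2$ for $l\ge1$. The kernel consists of the six modes displayed in \eqref{modes}, and all other eigenvalues are at least $4$.

For $\kappa\ge3/4$ the operator $L_\kappa=-\pa_r^2+\kappa r^{-2}$ is essentially self-adjoint on $C_c^\infty(0,\infty)$ \cite[Appendix to Section X.1]{RS}. On this space,
\[
\|L_\kappa f\|^2=\|f''\|^2+2\kappa\|f'/r\|^2+(\kappa^2-6\kappa)\|f/r^2\|^2,\qquad\|f'/r\|^2\ge\tfrac94\|f/r^2\|^2 .
\]
Hence $\|L_\kappa f\|^2\simeq\|f''\|^2+\kappa\|f'/r\|^2+\kappa^2\|f/r^2\|^2$, uniformly in $\kappa\ge4$. Summing over these modes and using \eqref{hardy}, we obtain a nonnegative self-adjoint operator on the fields $\psi^\perp$, with domain $H^2$ and form domain $H^1$.

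On the six remaining modes $L=-\pa_r^2$. We choose the nonnegative self-adjoint realization given by
\begin{equation}\label{bc0}
\alpha'(0)=0,\qquad(r\theta)|_{r=0}=0 .
\end{equation}
Subtracting cut-offs of $\alpha(0)$ and of $r\theta(0)$ leaves functions $f\in H^2(0,\infty)$ with $f(0)=f'(0)=0$. By Hardy's inequality these are exactly the $f\in L^2$ with $f'',f'/r,f/r^2\in L^2$, that is, with $\psi\in H^2$. The form domain is given by $\alpha\in H^1(0,\infty)$ and $r\theta\in H^1_0(0,\infty)$, and it is treated in the same way. This proves the assertion in the model case.

\step{Step 2: Localization.}
Choose a smooth partition $\beta_0^2+\sum_{j\ge1}\beta_j^2=1$, with $\beta_j$ supported in $B^j$ and equal to $1$ near $a_j$. Let $Q_j$ be the form of Step 1, transferred to $a_j$ by $R_j$, and let $Q_0(\psi)=\int(|\na\psi|^2-|\na\bar d|^2|\psi|^2)$. The form
\[
\sum_{j\ge0}\Big(Q_j(\beta_j\psi)-\int|\na\beta_j|^2|\psi|^2\Big)
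\]
is closed and bounded below on $\bD_{1/2}$. It coincides with $Q_0$ away from the defects and with $Q_j$ near $a_j$, so the associated operator acts as $L$. Its domain is $\bD$, by Step 1 near the defects and by $H^2$ regularity for the Dirichlet problem elsewhere.
\end{proof}

We fix a constant $c_0$ such that $\Lambda=L+c_0\ge1$. We equip $\bD$ and $\bD_{1/2}$ with the norms $\|\Lambda\psi\|_{L^2}$ and $\|\Lambda^{1/2}\psi\|_{L^2}$, which are equivalent to the direct sum norms and independent of $\rho$.

\begin{remark}
In the model case, $\pa_t\psi+L\psi=0$ gives $\pa_t\alpha=\pa_r^2\alpha$ with the Neumann condition \eqref{bc0}, and the displacement of the defect is $\alpha(0,t)$. At the linear level the defect thus behaves like the free end of an overdamped string.
\end{remark}

\section{Proof of Theorem \ref{thm:wp}}\label{sec4}

Fix $(q_0,u_0,d_0)\in\X$, with fluid domain $\mcF_0$ and defects $(a_j,R_j)$. By mollifying, gluing and normalizing, we find a map $\bar d$ on $\mcF_0$ as in Section \ref{sec3} such that
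\[
\gamma:=d_0-\bar d\quad\text{satisfies}\quad\|\gamma\|_{L^\infty}\le\delta\le1/4 .
\]
Then $\gamma\in H^2(\mcF_0)$ and $\gamma(a_j)=0$, and the same holds for $w_0=Pd_0=P\gamma$. We will choose first $\delta$ and $\bar d$, and then $\rho$. Let $V=V(q_0)$, let $\mathcal H$ be its closure in $L^2(\Om)$, and set
\[
X_1=\R^{6N}\times V\times\bD,\qquad X_{1/2}=\R^{6N}\times\mathcal H\times\bD_{1/2},\qquad X_0=\R^{6N}\times V'\times\bL^2 .
\]
The scalar product of $X_{1/2}$ identifies $X_0$ with $X_1'$. In the last component the pairing is $\int f\cdot\Lambda\psi$.

\subsection{Coordinates on the state space}
Choose smooth cut-offs $\eta_i$ equal to $1$ near the particles, whose supports are disjoint from each other, from $\pa\Om$ and from the $\overline{B^j}$. Let $z=(\xi,v,\psi)\in X_1$ be close to $z_0=(0,u_0,0)$, with $\xi=(\xi_i^{\rm tr},\xi_i^{\rm rot})_{i\le N}$. Using \eqref{modes}, define
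\[
A=\sum_j\chi_j\alpha_j(0),\qquad\Theta=\sum_j\chi_jR_j[\theta_j]R_j^\top,\qquad w=\psi+(A\cdot\na)\bar d-\Theta\bar d .
\]
The linear map $\psi\mapsto(\Theta,w)$ is bounded from $\bD$ to $H^2\times\bH^2$, and from $\bD_{1/2}$ to $H^1\times\bH^1$. The second property is the reason for using the whole profile $\theta_j(r)$ rather than $\theta_j(0)$. With $h_i^0$ the centres in the configuration $q_0$, put
\begin{gather*}
\Phi(y)=y+A(y)+\sum_i\eta_i(y)\big(\xi_i^{\rm tr}+(e^{[\xi_i^{\rm rot}]}-\mathbb I_3)(y-h_i^0)\big),\qquad\mathbb B=\frac{\na\Phi}{\det\na\Phi},\\
\mathbb U=\exp\Big(\Theta+\sum_i\eta_i[\xi_i^{\rm rot}]\Big),\qquad\Pi(k)=k+\sqrt{1-|k|^2}\,\bar d .
\end{gather*}
The diffeomorphism $\Phi$ is smooth and depends analytically on finitely many parameters. It is rigid near the particles and a translation near the defects. We associate with $z$ the configuration $q$ obtained by applying $\Phi$ to $q_0$, and the fields $u,d$ given by
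\begin{equation}\label{chart}
u\circ\Phi=\mathbb Bv,\qquad d\circ\Phi=\mathbb U\,\Pi(w_0+w).
\end{equation}
The first formula is the Piola transform, as is customary for moving domains \cite{IW}. It maps $V$ onto $V(q)$.

\begin{lemma}\label{lem:chart}
If $\rho$ is small, \eqref{chart} is a homeomorphism from a neighbourhood of $z_0$ in $X_1$ onto a neighbourhood of $(q_0,u_0,d_0)$ in $\X$. A curve $z(t)$ is smooth in $X_1$ if and only if the configuration and the defect data are smooth and $(u,g)\circ\Phi$ is smooth in $H^1\times H^2$.
\end{lemma}

\begin{proof}
Let $\Theta^\circ=\sum_j\chi_jR_j[\theta_j(0)]R_j^\top$, and consider first \eqref{chart} with $\Theta^\circ$ in place of $\Theta$ in the definitions of $\mathbb U$ and $w$. The resulting $d$ is a hedgehog map satisfying \eqref{bc:d}, with defect data $(a_j+\alpha_j(0),R_je^{[\theta_j(0)]})$. Conversely, a nearby state determines $\xi$, $\alpha_j(0)$ and $\theta_j(0)$. These determine $\Phi$ and $\mathbb U$, and then $v$ and $w=P\mathbb U^{-1}(d\circ\Phi)-w_0\in\bH^2$. By \eqref{hardy}, both assertions hold for these simpler coordinates.

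The passage from \eqref{chart} to the simpler coordinates is the map
\[
\psi\mapsto Pe^{-\Theta^\circ}e^{\Theta}\Pi(w_0+w)-w_0+\Theta^\circ\bar d-(A\cdot\na)\bar d .
\]
It is analytic near $0$ in $\bD$, because $H^2$ is a Banach algebra and because $e^{-\Theta^\circ}e^\Theta-\mathbb I_3$ and $\Pi(w_0+w)-\bar d$ lie in $\mcW$ on each $B^j$. Its derivative at $0$ is $\psi\mapsto\psi+P(\Theta-\Theta^\circ)\gamma$. By \eqref{hardy} and \eqref{small}, the last term has norm at most $C\rho^{1/2}\|\psi\|_{\bD}$ with $C$ independent of $\rho$. The inverse function theorem concludes the proof.
\end{proof}

\subsection{The equations in coordinates}
We write $\tilde f=f\circ\Phi$ and $\tilde\na\tilde f=\na\tilde f(\na\Phi)^{-1}$, and denote time derivatives at fixed $y$ by a dot. For $\varphi\in V$ let $\zeta\circ\Phi=\mathbb B\varphi$. Along a smooth curve $z(t)$,
\begin{align}
\int_\Om\pa_tu\cdot\zeta\,dx&=\int_\Om\big(\mathbb B\dot v+\dot{\mathbb B}v-\tilde\na\tilde u\,\dot\Phi\big)\cdot(\na\Phi)\varphi\,dy,\label{M:v}\\
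P\mathbb U^{-1}\widetilde{\pa_td}&=\dot w+P\mathbb U^{-1}\big(\dot{\mathbb U}\,\Pi(w_0+w)-\tilde\na\tilde d\,\dot\Phi\big).\label{M:psi}
\end{align}
Both sides of \eqref{sys:d} are orthogonal to $d$, and $P\mathbb U^{-1}$ is injective on $\tilde d^\perp$. So no information is lost by applying $P\mathbb U^{-1}$. The motion of the particles is an analytic equation $\dot\xi=F_\xi(\xi,v)$. We substitute it for $\dot\xi$ in \eqref{M:v} and \eqref{M:psi}, and move the resulting terms to the right-hand side. The system becomes
\begin{equation}\label{abstract}
\mcM(z)\dot z=F(z).
\end{equation}
The components of $\mcM(z)\dot z$ are $\dot\xi$ and the expressions \eqref{M:v}, \eqref{M:psi} with $\dot\xi$ set to zero. The map $F$ collects $F_\xi$ and all remaining terms of \eqref{sys:u} and \eqref{sys:d}.

Let $\mathcal J:\bar d^\perp\to d_0^\perp$ be the pointwise inverse of $P$, so that $|\mathcal Jk-k|\le C\delta|k|$ with an absolute constant $C$. Define $\mcA\in\mathcal L(X_1,X_0)$ by
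\[
\mcA z=\Big(\xi,\ \ \varphi\mapsto\int_{\mcF_0}\big(\mcV_{d_0}(Dv,D\varphi)+\mathcal J\Lambda\psi\cdot\mcT_{d_0}\varphi\big),\ \ \Gamma\Lambda\psi-P\mcT_{d_0}v\Big).
\]
The two coupling terms almost cancel:
\[
\langle\mcA z,z\rangle=|\xi|^2+\int_{\mcF_0}\Big(\mcV_{d_0}(Dv,Dv)+\Gamma|\Lambda\psi|^2+(\mathcal J-\mathbb I_3)\Lambda\psi\cdot\mcT_{d_0}v\Big).
\]
We have $\|\na v\|_{L^2(\Om)}^2=2\|Dv\|^2_{L^2(\mcF_0)}$, and the norm of $\mcT_{d_0}$ does not depend on $\bar d$. By \eqref{eq:visc} we can therefore fix $\delta$, and then $\bar d$, so that $\mcA$ is coercive: $\langle\mcA z,z\rangle\ge c\|z\|_{X_1}^2$. Note that $\mcA$ does not depend on $\rho$.

\begin{lemma}\label{lem:maps}
The maps $F:X_1\to X_0$ and $\mcM:X_1\to\mathcal L(X_{1/2})$ are analytic near $z_0$. Given $\eps>0$, for all small $\rho$ we have $\|\mcM(z_0)-I\|\le\eps$, and $F'(z_0)+\mcA$ is within distance $\eps$ of a compact operator.
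\end{lemma}

\begin{proof}
\step{Step 1: Analyticity of $F$.}
Away from the defects, $\tilde d\in H^2$ depends analytically on $z$. On $B_\rho(a_j)$ the map $\Phi$ is a translation, and $\tilde d=e^{\Theta(a_j)}\bar d+k$ with $k\in\mcW$ analytic in $z$. By \eqref{eq:H}, $\tilde H\in L^2$ is analytic in $z$. So are $\tilde d\in L^\infty$, the pull-back of $\mcT_d$ in $\mathcal L(V,L^2)$, and $\mcB$, the last one by the trace theorem. The convective term and the terms coming from $\dot\xi$ are analytic with values in $L^{3/2}$ in the momentum equation, and in $H^1$ in the director equation.

\step{Step 2: The operator $\mcM$.}
For $\dot\xi=0$ the expression \eqref{M:psi} equals
\[
\dot\psi+P\big(\mathbb U^{-1}\dot{\mathbb U}\,\Pi(w_0+w)-\dot\Theta\bar d\big)-P\big(\mathbb U^{-1}\tilde\na\tilde d-\na\bar d\big)\dot A .
\]
If $\dot\psi\in\bD_{1/2}$, then $\dot\Theta$ and $\mathbb U^{-1}\dot{\mathbb U}=\int_0^1e^{-s\Theta}\dot\Theta e^{s\Theta}ds$ lie in $H^1$. Moreover $\mathbb U^{-1}\tilde\na\tilde d-\na\bar d\in H^1$, since the singular terms cancel. Thus the last two terms above lie in $\bH^1$, and they depend analytically on $z$. The expression \eqref{M:v} defines an element of $\mathcal H$, also analytically in $z$.

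At $z_0$, the nonzero components of $(\mcM(z_0)-I)\dot z$ are
\[
P\big(\dot\Theta\gamma-(\dot A\cdot\na)\gamma\big)\quad\text{and the projection on $\mathcal H$ of}\quad(u_0\cdot\na)\dot A-(\dv\dot A)u_0-(\dot A\cdot\na)u_0 .
\]
By \eqref{hardy} and \eqref{small}, their norms in $H^1$ and $L^2$ are at most
\[
C\Big(\rho^{1/2}+\sum_j\big\||\na^2\gamma|+|\na\gamma|/r+|\na u_0|+|u_0|/r\big\|_{L^2(B_{2\rho}(a_j))}\Big)\|\dot\psi\|_{\bD_{1/2}},
\]
with $C$ independent of $\rho$. The factor in parentheses tends to zero with $\rho$.

\step{Step 3: Linearization of the tension.}
Let $K=P\mathbb U^{-1}\tilde H$. Modulo operators of finite rank we may restrict to variations with $\xi=0$ and $\psi\in\bH^2$, using a projection that does not depend on $\rho$. Then $\Phi=\mathrm{id}$, $\psi=w+\Theta\bar d$, and $\|\Theta\|_{H^2}\le C\|\psi\|_{\bD}$ uniformly in $\rho$. For $k\perp\bar d$ and $s=\sqrt{1-|k|^2}$, the tension of $\Pi(k)$ satisfies
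\begin{equation}\label{PH}
PH(\Pi(k))=P\Delta k+2(\na s\cdot\na)\bar d+sP\Delta\bar d+|\na\Pi(k)|^2k .
\end{equation}
The derivative of \eqref{PH} at $k=w_0$ in the direction $w$ differs from $-Lw$ by a term bounded pointwise by
\[
C\big(|\na\gamma|+|\gamma|/r\big)\big(|\na w|+|w|/r+|w||\na\gamma|\big),
\]
where $r$ is now the distance to the defects, truncated at $1$. The first factor is in $L^6$, and $w\mapsto(\na w,w/r,w\otimes\na\gamma)$ is compact from $\bH^2$ to $L^3$. Hence this term is a compact operator of $w$.

The derivative of $K$ in the direction $\Theta$ is
\[
P\Big((\Delta\Theta)d_0+2\sum_l(\pa_l\Theta)\pa_ld_0+2\sum_l\big(\pa_ld_0\cdot(\pa_l\Theta)d_0\big)d_0\Big).
\]
With $\bar d$ in place of $d_0$ this equals $-L(\Theta\bar d)$, because $\bar d$ is harmonic on the support of $\Theta$. The difference is bounded by $C|\na^2\Theta||\gamma|+C|\na\Theta|(|\na\gamma|+|\gamma|/r)$. By \eqref{small} we conclude that
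\begin{equation}\label{Kprime}
K'(z_0)=-\Lambda+O(\rho^{1/2})+\text{compact}.
\end{equation}

\step{Step 4: Linearization of $F$.}
We keep the restriction of Step 3. The variations of $\mathbb U$ and $\tilde d$ then lie in $H^2$, which embeds compactly in $L^\infty\cap W^{1,3}$. The terms in which these variations multiply the fixed functions $\na u_0,H(d_0)\in L^2$ or $u_0\in L^6$ are therefore compact. In particular the derivative of $\tilde H$ is $\mathcal JK'(z_0)$ plus a compact operator. The terms $F_\xi$ and $\mcB$ have finite rank. The remaining terms of Step 1 are compact, since $L^{3/2}\to V'$ and $H^1\to L^2$ are. By \eqref{Kprime}, what is left is $-\mcA+O(\rho^{1/2})$.
\end{proof}

\subsection{The abstract problem}
The operator $\mcM(z)$ need not be bounded on $X_0$, so we cannot simply invert it in \eqref{abstract}. We use maximal regularity in $X_0$ and in $X_{1/2}$ at the same time.

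\begin{proposition}\label{prop:abstract}
There is $\eps>0$, depending only on $\mcA$ and the three spaces, with the following property. If $F$ and $\mcM$ satisfy the conclusions of Lemma \ref{lem:maps} for this $\eps$, then there are $T>0$, an open neighbourhood $\mathcal O$ of $z_0$ in $X_1$, and a continuous map
\[
\mathcal O\ni z_1\mapsto Z(\cdot,z_1)\in C([0,T];X_1)
\]
such that $Z(\cdot,z_1)\in C^\infty((0,T);X_1)$ solves \eqref{abstract} with initial value $z_1$. Any solution of this regularity starting from $z_1$ coincides with $Z(\cdot,z_1)$ as long as it stays in $\mathcal O$ and $t\le T$.
\end{proposition}

\begin{proof}
\step{Step 1: The linear estimate.}
For $0<T\le1$ set
\[
[f]_{\beta,\nu,X}=\sup_{0<\tau\le T}\tau^\nu\|f(\tau\,\cdot)\|_{C^\beta([1/2,1];X)} .
\]
We use weighted H\"older maximal regularity \cite[Section 4.3]{Lun}: if $-\mcA$ generates an analytic semigroup on $X$, $0<\beta<1$ and $0\le\nu<1$, then $y(t)=\int_0^te^{-(t-s)\mcA}f(s)\,ds$ satisfies
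\[
[\dot y]_{\beta,\nu,X}+[\mcA y]_{\beta,\nu,X}\le C[f]_{\beta,\nu,X},
\]
with $C$ independent of $T\le1$. Since $\mcA$ is coercive, $-\mcA$ generates analytic semigroups on $X_0$, with domain $X_1$, and on $X_{1/2}$ \cite[Section 3.6]{Tan}.

Let $Y_T$ be the Banach space of functions $y\in C([0,T];X_{1/2})$ with $y(0)=0$ and
\[
\|y\|_{Y_T}=[y]_{3/4,0,X_1}+[\dot y]_{1/4,1/2,X_{1/2}}<\infty .
\]
We claim that the solution of $\dot y+\mcA y=f_0+f_1$, $y(0)=0$, satisfies
\begin{equation}\label{maxreg}
\|y\|_{Y_T}\le C_{\mcA}\big([f_0]_{3/4,0,X_0}+[f_1]_{1/4,1/2,X_{1/2}}\big).
\end{equation}
Treat the two terms separately, normalize their norms to one, and put $y_\tau=y(\tau\,\cdot)$ on $[1/2,1]$. For $f_0$, maximal regularity bounds $y_\tau$ by $C$ in $C^{3/4}(X_1)$ and by $C\tau$ in $C^{7/4}(X_0)$. Applying $\|y\|_{X_{1/2}}^2\le C\|y\|_{X_0}\|y\|_{X_1}$ to second differences in time, we get the bound $C\tau^{1/2}$ in $C^{5/4}(X_{1/2})$. For $f_1$, maximal regularity bounds $y_\tau$ by $C\tau^{1/2}$ in $C^{5/4}(X_{1/2})$, and $\mcA y_\tau$ by $C\tau^{-1/2}$ in $C^{1/4}(X_{1/2})$. Applying $c\|y\|^2_{X_1}\le\|\mcA y\|_{X_{1/2}}\|y\|_{X_{1/2}}$ to second differences, we get the bound $C$ in $C^{3/4}(X_1)$. This proves \eqref{maxreg}.

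\step{Step 2: Existence.}
For $\lambda$ near $1$ we solve $\mcM(z)\dot z=\lambda F(z)$ with $z=z_1+y$. Let $\mathcal G(y)$ be the solution of the linear problem with
\[
f_0=\lambda F(z_1+y)+\mcA y,\qquad f_1=\big(I-\mcM(z_1+y)\big)\dot y .
\]
Superposition by analytic maps, and multiplication, are smooth operations on H\"older spaces. Hence $\mathcal G$ is a smooth function of $(y,z_1,\lambda)$ with values in $Y_T$. Since a compact operator is bounded by $\eps\|k\|_{X_1}+C\|k\|_{X_{1/2}}$, we have
\[
\|(F'(z_0)+\mcA)k\|_{X_0}\le2\eps\|k\|_{X_1}+C\|k\|_{X_{1/2}} .
\]
Moreover $[k]_{3/4,0,X_{1/2}}\le CT^{1/2}\|k\|_{Y_T}$ for $k\in Y_T$. On the ball $\|y\|_{Y_T}\le\varrho$ the Lipschitz constant of $\mathcal G$ is thus at most
\[
C'_{\mcA}\,\eps+C\big(\varrho+\|z_1-z_0\|_{X_1}+|\lambda-1|+T^{1/2}\big).
\]
Fix $\eps$ with $C'_{\mcA}\eps\le1/4$. The Lipschitz constant is then at most $1/2$ when the other quantities are small.

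By \eqref{maxreg}, the response to a constant force $f$ has norm at most $C\|f\|_{X_0}$, and at most $CT^{1/2}\|f\|_{X_{1/2}}$ if $f\in X_{1/2}$. By density it tends to zero with $T$ for every $f\in X_0$. Hence $\|\mathcal G(0)\|_{Y_T}\le\varrho/4$ for small $T$ and all $z_1$ in a neighbourhood $\mathcal O$ of $z_0$. We obtain a unique fixed point $y_\lambda$ in the ball, and it depends smoothly on $(z_1,\lambda)$. For $T'\le T$ we have $\|y_\lambda\|_{Y_{T'}}\le2\|\mathcal G(0)\|_{Y_{T'}}$, so $y_\lambda$ is continuous in $X_1$ at $t=0$. Put $Z(\cdot,z_1)=z_1+y_1$.

\step{Step 3: Smoothness and uniqueness.}
We use Angenent's parameter trick \cite{Ang}. For $\lambda\le1$, the function $y_1(\lambda\,\cdot)$ lies in the same ball and solves the problem with parameter $\lambda$. Therefore $y_1(\lambda t)=y_\lambda(t)$ is smooth in $\lambda$, and $y_1\in C^\infty((0,T);X_1)$.

Let $z$ be another solution with values in $\mathcal O$. For $s>0$, the $Y_{T'}$ norm of $z(s+\cdot)-z(s)$ tends to zero with $T'$. So $z(s+t)=Z(t,z(s))$ for small $t$. The same argument shows that two smooth solutions which agree at some time, with value in $\mathcal O$, agree slightly longer. The identity therefore persists while $z$ stays in $\mathcal O$ and $t\le T$. Finally let $s\to0$.
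\end{proof}

\subsection{Conclusion of the proof}
We fix $\rho$ so small that Lemma \ref{lem:chart} and Proposition \ref{prop:abstract} apply, and that the term $O(\rho^{1/2})$ in \eqref{Kprime} has norm less than one.

\step{Step 1: Interior smoothness.}
The curve $Z(\cdot,z_1)$ gives a curve in $\X$ that satisfies \eqref{sys:d} and \eqref{sys:u}. By Lemma \ref{lem:chart}, it is a strong solution once we prove smoothness in the open fluid region away from the defects. Put $\mathsf n=\pa_td+(u\cdot\na)d$. Eliminating $H$ from \eqref{eq:sigma} gives
\[
\sigma:G=\mcV_d(Du,G^s)+\Gamma^{-1}S_d(\na u)\cdot S_d(G)-\Gamma^{-1}\mathsf n\cdot S_d(G).
\]
By \eqref{eq:visc}, equation \eqref{eq:u} is then an elliptic system of Stokes type for $(u,p)$, with H\"older coefficients. Its data are $\pa_tu+(u\cdot\na)u$, $\dv(\na d\odot\na d)$ and $\dv(S_d^*\mathsf n)$. In addition,
\[
\Delta d=\Gamma^{-1}\big(\mathsf n-S_d(\na u)\big)-|\na d|^2d .
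\]
Write these equations in the smooth frame $\Phi$. Apply interior $L^p$ estimates, first for $\tilde u$ and then for $\tilde d$, to the equations and successively to their time derivatives. All the memberships below are local, and hold together with all time derivatives. We start from $(\tilde u,\tilde d)\in H^1\times H^2$, so that $\mathsf n$, $|\na d|^2$ and $|u|^2$ are in $L^3$. This gives $W^{1,3}\times W^{2,3}$, and then $W^{1,6}\times W^{2,6}$. Since $W^{k,6}$ is an algebra for $k\ge1$, regularity $W^{k,6}\times W^{k+1,6}$ implies $W^{k+1,6}\times W^{k+2,6}$. Hence the solution is smooth.

\step{Step 2: Uniqueness and the maximal solution.}
Conversely, by Lemma \ref{lem:chart}, a strong solution lying in the range of the coordinates gives a solution of \eqref{abstract} in the class of Proposition \ref{prop:abstract}. Since every state is the centre of such coordinates, two strong solutions that agree at one time agree afterwards. This defines the maximal solution. Near each state the existence time is uniform and the solution depends continuously on the data. Covering a compact piece of trajectory by such neighbourhoods gives continuity of the semiflow. An accumulation point at a finite $T_*$ would allow us to continue beyond $T_*$.

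\step{Step 3: The energy identity and the law of motion.}
Consider any smooth curve $z(t)$ in $X_1$. Let $W=\dot\Phi\circ\Phi^{-1}$ and $\mathring d=\pa_td+(W\cdot\na)d$. Then $\mathring d\in H^1\cap L^\infty$ is orthogonal to $d$, vanishes on $\pa\Om$, and equals $\omega_i\times d$ on $\pa\mcS_i$. Differentiating $\mcE$ in the variables $y$ and using Lemma \ref{lem:stress}, we find
\begin{equation}\label{variation}
\frac{d\mcE}{dt}=\int_{\mcF}\big(\na d:\na\mathring d+\Sigma:\na W\big)=-\int_{\mcF}H\cdot\pa_td-\mcB(W).
\end{equation}
The defects do not contribute to the integration by parts in the first term, because $\int_{\pa B_r}|\na d|\to0$. For a solution, $\mcB(W)=\mcB(u)$. Inserting \eqref{sys:d} and adding \eqref{sys:u} with $\zeta=u$ gives \eqref{energy}.

Finally, near $a_j(t)$ we have $\pa_td=-r^{-1}R_j(\mathbb I_3-\hat y\otimes\hat y)a_j'+k$ with $k\in H^1$. The mean of $\mathbb I_3-\hat y\otimes\hat y$ on the sphere is $\frac23\mathbb I_3$, and $\int_{\pa B_r}|k|\le Cr^{3/2}$ by \eqref{hardy}. This proves \eqref{law} and completes the proof of Theorem \ref{thm:wp}.\qed

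\section{Proofs of Theorems \ref{thm:stab} and \ref{thm:min}}\label{sec5}

\subsection{Stability of local minimizers}
We follow Simon's method \cite{Sim}, with a correction for the inertia of the particles in the spirit of \cite{HJ}. We use the coordinates of Section \ref{sec4} centred at $(q_*,0,d_*)$, which corresponds to $z=0$, and we write $\mathsf x=(\xi,\psi)$. Choose smooth fields $\varphi_1,\dots,\varphi_{6N}\in V$ whose rigid components form a basis of $\R^{6N}$. We take them rigid near the particles, and zero near $\pa\Om$ and on the balls $B^j$. Let $\zeta_k\circ\Phi=\mathbb B\varphi_k$, and set
\[
G(\mathsf x)=\big((\mcB(\zeta_k))_{k},\,K\big)\in\R^{6N}\times\bL^2 .
\]

\step{Step 1: A gradient inequality.}
The maps $\mcE$ and $G$ are analytic near $0$ in $\R^{6N}\times\bD$, and $G'(0)$ is Fredholm by \eqref{Kprime}. Formula \eqref{variation} gives $\|\mcE'(\mathsf x)\|\le C\|G(\mathsf x)\|$. It also shows, by minimality, that $G(0)=0$.

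Let $\mathsf P$ and $\mathsf Q$ be bounded projections onto the kernel and the range of $G'(0)$. The map $\mathsf x\mapsto(\mathsf P\mathsf x,\mathsf QG(\mathsf x))$ is a local analytic diffeomorphism. Thus $\mathcal N=\{\mathsf QG=0\}$ is a finite dimensional analytic manifold, and for each small $\mathsf x$ there is $\mathsf x'\in\mathcal N$ with
\begin{equation}\label{near}
\|\mathsf x-\mathsf x'\|\le C\|G(\mathsf x)\| .
\end{equation}
On the segment from $\mathsf x$ to $\mathsf x'$ we have $\|\mcE'\|\le C\|G(\mathsf x)\|$, so $|\mcE(\mathsf x)-\mcE(\mathsf x')|\le C\|G(\mathsf x)\|^2$. Apply the \L ojasiewicz inequality to the analytic function $\mcE|_{\mathcal N}$ at $\mathsf x'$. We obtain, for some $\vartheta\in(0,1/2]$,
\begin{equation}\label{LS}
|\mcE(\mathsf x)-\mcE(0)|^{1-\vartheta}\le C\|G(\mathsf x)\| .
\end{equation}
Fix a small closed ball $\mathcal Q\subset\mathcal O$ around $0$, corresponding to a subset of $\mathcal U$, on which \eqref{near} and \eqref{LS} hold and $\mcE\ge\mcE(0)$.

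\step{Step 2: A Lyapunov function.}
Define
\[
f_k=\int_{\mcF}(\na d\odot\na d):D\zeta_k-\sum_i\omega_i^{\zeta_k}\cdot\int_{\mcF}d\times(\na\eta_i\cdot\na)d,\qquad
\mcD_0=\|\na u\|_{L^2}+\|H\|_{L^2},
\]
and $\mcD=\mcD_0+|f|$. Lemma \ref{lem:stress} and the identity $\sum_l\pa_l(d\times\pa_ld)=d\times H$ give $|f_k-\mcB(\zeta_k)|\le C\|H\|_{L^2}$. Hence $\mcD\simeq\|v\|_V+\|G(\mathsf x)\|$ on $\mathcal Q$. By \eqref{near},
\begin{equation}\label{compact}
\text{every sequence in $\mathcal Q$ with $\mcD\to0$ has a subsequence converging in $X_1$.}
\end{equation}

Consider a solution for as long as it stays in $\mathcal Q$. By \eqref{sys:d}, $\|\pa_td\|_{L^2}+|\dot\xi|\le C\mcD_0$. The integrands defining $f_k$ are supported away from $\pa\mcF$ and from the defects, in a region where $d$ is bounded in $H^2$. Differentiating in time and integrating by parts, we get $|\dot f_k|\le C\mcD_0$. By \eqref{sys:u},
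\[
\frac{d}{dt}\int_\Om u\cdot\zeta_k=f_k+O(\mcD_0).
\]
For a small fixed $c_1>0$, let $\mathscr L=E-\mcE(0)-c_1\sum_kf_k\int_\Om u\cdot\zeta_k$. Using \eqref{energy} and \eqref{LS}, we obtain
\[
\frac{d\mathscr L}{dt}\le-c\,\mcD^2,\qquad|\mathscr L|^{1-\vartheta}\le C\mcD .
\]
Let $\eps_0\le1$ be the initial value of $E-\mcE(0)$. Minimality and \eqref{energy} give $0\le E-\mcE(0)\le\eps_0$ and $\|u\|_{L^2}^2\le2\eps_0$, so $|\mathscr L|\le C\eps_0^{1/2}$. Where $\mathscr L\ne0$, the function $\operatorname{sgn}(\mathscr L)|\mathscr L|^\vartheta$ has derivative at most $-c\mcD$. On an interval where $\mathscr L=0$ we have $\mcD=0$. Extending $d$ by zero to the particles, we conclude that
\begin{equation}\label{length}
\int_0^t\mcD\le C\eps_0^{\vartheta/2},\qquad|\xi(t)-\xi(s)|+\|d(t)-d(s)\|_{L^1(\Om)}\le C\int_s^t\mcD .
\end{equation}

\step{Step 3: Global existence and convergence.}
Let $T$ be the time in Proposition \ref{prop:abstract}. Since $Z(\cdot,0)=0$, there is a smaller ball $\mathcal Q'$ around $0$ such that solutions starting in $\mathcal Q'$ stay in $\mathcal Q$ on $[0,T]$. By \eqref{compact} and the injectivity of the coordinates, there is $\eps_1>0$ such that every $z\in\mathcal Q$ with
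\begin{equation}\label{trap}
\mcD+|\xi|+\|d-d_*\|_{L^1(\Om)}\le\eps_1
\end{equation}
lies in $\mathcal Q'$.

Put $s_0=0$. Suppose that $z\in\mathcal Q$ on $[0,s_m]$ and that $z(s_m)\in\mathcal Q'$. Then $z\in\mathcal Q$ on $[0,s_m+T]$. Choose $s_{m+1}\in[s_m+T/2,s_m+T]$ with $\mcD(s_{m+1})\le\frac2T\int_{s_m}^{s_m+T}\mcD$. If the initial value is close enough to $0$, independently of $m$, then \eqref{length} implies \eqref{trap} at time $s_{m+1}$. By induction the solution is global and stays in $\mathcal Q$.

By \eqref{length}, $\mcD(s_m)\to0$, and $(\xi(t),d(t))$ converges in $\R^{6N}\times L^1$. By \eqref{compact}, $z(s_m)$ then converges in $X_1$ to some $z_\infty\in\mathcal Q$ with $\mcD=0$, which is an equilibrium. Continuity of $Z$ at $z_\infty$ gives $z(t)\to z_\infty$. Theorem \ref{thm:stab} is proved.\qed

\subsection{Proof of Theorem \ref{thm:min}}
\mbox{}
\step{Step 1: Minimizers are hedgehog maps.}
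For each admissible $q$ the class of competitors is nonempty. Indeed, a generic smooth $\R^3$-valued extension of the boundary data has nondegenerate zeros, and normalizing it gives a map of finite energy. So a minimizer $d$ exists. We use three known results.
\begin{itemize}
\item The map $d$ is smooth up to the boundary outside finitely many interior points, near which $|\na^kd|\le C_kr^{-k}$ \cite{SU1,SU2}.
\item At each such point the tangent map is $\bar d=R\hat y$ with $R\in O(3)$ \cite{BCL}.
\item The convergence to it has a power rate: $|d-\bar d|+r|\na(d-\bar d)|\le Cr^\nu$ for some $\nu\in(0,1/2)$ \cite{Sim,GW}.
\end{itemize}
It remains to improve the rate. Let $w=Pd$ and $\nu'=\min(2\nu,3/4)$. Equation \eqref{PH} with $H=0$ gives $|Lw|\le Cr^{\nu'-2}$. The projection $w_1$ of $w$ on the six modes of \eqref{modes} satisfies $(rw_1)''=O(r^{\nu'-1})$ and $w_1\to0$. Hence $w_1=O(r^{\nu'})$. The function $m(r)=\|w^\perp(r\,\cdot)\|_{L^2(\mathbb S^2)}$ satisfies
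\[
-m''-\frac2rm'+\frac4{r^2}m\le Cr^{\nu'-2},\qquad m(0+)=0,
\]
in the weak sense. Since $\nu'(\nu'+1)<4$, comparison with a multiple of $r^{\nu'}$ gives $m=O(r^{\nu'})$. Elliptic estimates on annuli now yield
\[
|w|+r|\na w|\le Cr^{\nu'},\qquad\|\na^2w\|_{L^2(B_{2r}\setminus B_r)}\le Cr^{\nu'-1/2}.
\]
After finitely many repetitions we reach the exponent $3/4$. Then $w\in\mcW$, and so $d-\bar d=\Pi(w)-\bar d\in\mcW$. This proves (1).

\step{Step 2: Anchoring that points into the fluid.}
Count $\R^3\setminus\Om$ as a solid, and let $\mathsf h$ be the smallest distance between two solids. If $\mathsf h$ is small, the two nearest surfaces are graphs over a disc $\{|x'|<r_0\}$ of fixed small radius, and the gap between them is at most $\mathsf h+C|x'|^2$. By the uniform interior ball condition, this gap contains only fluid. The normals on its two sides are almost opposite, so the boundary values of $d$ differ by at least a fixed constant. Integrating across the gap,
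\[
\mcE\ge c\int_{|x'|<r_0}\frac{dx'}{\mathsf h+C|x'|^2}\ge c'\log\frac1{\mathsf h}-C .
\]
Together with \eqref{energy}, this gives the bound on the distances. It also shows that the configurations along a minimizing sequence for $\mcE$ stay in a compact set of admissible configurations. We pull back to a limiting domain and use weak lower semicontinuity to obtain a minimizing pair $(q_*,d_*)$. By (1), $(q_*,0,d_*)\in\X$. Finally, the Poincar\'e--Hopf theorem gives $\sum_j\det R_j=-\chi(\overline\mcF)$, and this Euler characteristic is $N+1$ in the case of balls. This proves (2).

\step{Step 3: Finite lifetime.}
Let $a$ be a defect of $d(t)$. Repeat the proof of Lemma \ref{lem:stress} on $\Om\setminus B_r(a)$ with $\zeta=\mathfrak h(\cdot-a)$, as in the monotonicity formula. We have $\Sigma:\na\zeta=|(\zeta\cdot\na)d|^2/|x-a|\ge0$. On $\pa\Om$ we have $\Sigma n\cdot\zeta=-\frac12|\pa_nd|^2\,\zeta\cdot n\le0$, because $b$ is constant and $\Om$ is convex. By \eqref{flux}, the contribution of $\pa B_r(a)$ tends to $-4\pi$. Therefore
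\[
4\pi\le\int_\Om H\cdot(\zeta\cdot\na)d\le\|H\|_{L^2}(2E)^{1/2}.
\]
By \eqref{energy}, $\frac d{dt}E^2\le-16\pi^2\Gamma$ on $(0,T_*)$. This proves (3).\qed

\begin{remark}
Here is an example in which the motion of a defect is visible. Let $\Om$ be the unit ball, $N=0$ and $b(x)=x$. By \cite{BCL}, $\mathfrak h$ is the unique minimizer, with $\mcE=4\pi$. For any equilibrium, \eqref{stress} with $\zeta=x$ gives $\mcE=4\pi-\frac12\int_{\pa\Om}|\pa_nd|^2$, so $\mathfrak h$ is the only equilibrium. By Theorem \ref{thm:stab}, a slightly displaced hedgehog travels back to the centre.
\end{remark}

\section{Appendix}

{\bf The Leslie stress.} Let $(\na u)_{kl}=\pa_lu_k$, $G^a=G-G^s$, $P_d=\mathbb I_3-d\otimes d$ and $\mathsf N=\pa_td+(u\cdot\na)d-(\na u)^ad$. Leslie's constitutive laws \cite{Les} are
\begin{gather*}
\sigma=\mu_1(d\cdot Du\,d)\,d\otimes d+\mu_2\mathsf N\otimes d+\mu_3d\otimes\mathsf N+\mu_4Du+\mu_5(Du\,d)\otimes d+\mu_6d\otimes(Du\,d),\\
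\gamma_1\mathsf N+\gamma_2P_dDu\,d=H,\qquad\gamma_1=\mu_3-\mu_2>0,\qquad\gamma_2=\mu_6-\mu_5 .
\end{gather*}
Under Parodi's relation $\gamma_2=\mu_2+\mu_3$, the elimination of $\mathsf N$ gives \eqref{eq:d} and \eqref{eq:sigma} with $\Gamma=1/\gamma_1$, $S_d(G)=G^ad-\frac{\gamma_2}{\gamma_1}P_dG^sd$, and
\[
\mcV_d(G,G')=\mu_1(d\cdot Gd)(d\cdot G'd)+\mu_4\,G:G'+(\mu_5+\mu_6)\,Gd\cdot G'd-\frac{\gamma_2^2}{\gamma_1}P_dGd\cdot P_dG'd .
\]
Thus \eqref{eq:visc} expresses strict positivity of the dissipation.

{\bf The weak formulation \eqref{ws:u}.} Multiply \eqref{eq:u} by $\zeta\in V(q)$ and integrate by parts in $\mcF$. On $\mcS_i$ write $\zeta=\ell_i^\zeta+\omega_i^\zeta\times(x-h_i)$. By \eqref{eq:newton}, the boundary term is
\[
\int_{\pa\mcS_i}\mathbb Tn\cdot\zeta=-m_i\ell_i'\cdot\ell_i^\zeta-(J_i\omega_i)'\cdot\omega_i^\zeta-\omega_i^\zeta\cdot\int_{\pa\mcS_i}d\times\pa_nd .
\]
The first two terms on the right add up to $-\int_{\mcS_i}(\pa_tu+(u\cdot\na)u)\cdot\zeta$, which gives \eqref{ws:u}.

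\begin{thebibliography}{99}
\bibitem{Ang} {\sc S. B. Angenent}, {\em Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A, 115 (1990), pp.~91--107.
\bibitem{Beh} {\sc T. Behrndt}, {\em Mean curvature flow of Lagrangian submanifolds with isolated conical singularities}, preprint, 2011.
\bibitem{BBHR} {\sc T. Binz, F. Brandt, M. Hieber, and A. Roy}, {\em Interaction of liquid crystals with a rigid body}, arXiv:2310.17175.
\bibitem{BHR} {\sc F. Brandt, M. Hieber, and A. Roy}, {\em Dynamics of the general $Q$-tensor model interacting with a rigid body}, arXiv:2501.01181.
\bibitem{BN} {\sc F. Brandt and V. Nguyen}, {\em Existence of global weak solutions for a simplified Ericksen--Leslie fluid interacting with a rigid body}, arXiv:2611.20677.
\bibitem{BCL} {\sc H. Brezis, J.-M. Coron, and E. H. Lieb}, {\em Harmonic maps with defects}, Comm. Math. Phys., 107 (1986), pp.~649--705.
\bibitem{Cor} {\sc J.-M. Coron}, {\em Nonuniqueness for the heat flow of harmonic maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 7 (1990), pp.~335--344.
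\bibitem{GSV} {\sc E. C. Gartland, A. M. Sonnet, and E. G. Virga}, {\em Elastic forces on nematic point defects}, Contin. Mech. Thermodyn., 14 (2002), pp.~307--319.
\bibitem{GRZ} {\sc Z. Geng, A. Roy, and A. Zarnescu}, {\em Global existence of weak solutions for a model of nematic liquid crystal-colloidal interactions}, arXiv:2310.16245.
\bibitem{GW} {\sc R. Gulliver and B. White}, {\em The rate of convergence of a harmonic map at a singular point}, Math. Ann., 283 (1989), pp.~539--549.
\bibitem{HJ} {\sc A. Haraux and M. A. Jendoubi}, {\em Convergence of solutions of second-order gradient-like systems with analytic nonlinearities}, J. Differential Equations, 144 (1998), pp.~313--320.
\bibitem{IW} {\sc A. Inoue and M. Wakimoto}, {\em On existence of solutions of the Navier--Stokes equation in a time dependent domain}, J. Fac. Sci. Univ. Tokyo Sect. IA Math., 24 (1977), pp.~303--319.
\bibitem{KW} {\sc J. Kortum and C. Wang}, {\em Existence and compactness of global weak solutions of three-dimensional axisymmetric Ericksen--Leslie system}, arXiv:2403.18559.
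\bibitem{LR} {\sc R. Lasarzik and M. E. V. Reiter}, {\em Analysis and numerical approximation of energy-variational solutions to the Ericksen--Leslie equations}, arXiv:2210.17242.
\bibitem{Les} {\sc F. M. Leslie}, {\em Some constitutive equations for liquid crystals}, Arch. Rational Mech. Anal., 28 (1968), pp.~265--283.
\bibitem{LW} {\sc F. Lin and C. Wang}, {\em Global existence of weak solutions of the nematic liquid crystal flow in dimension three}, Comm. Pure Appl. Math., 69 (2016), pp.~1532--1571.
\bibitem{Lun} {\sc A. Lunardi}, {\em Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, Basel, 1995.
\bibitem{Mus} {\sc I. Mu\v sevi\v c, M. \v Skarabot, U. Tkalec, M. Ravnik, and S. \v Zumer}, {\em Two-dimensional nematic colloidal crystals self-assembled by topological defects}, Science, 313 (2006), pp.~954--958.
\bibitem{PR} {\sc L. M. Pismen and B. Y. Rubinstein}, {\em Motion of interacting point defects in nematics}, Phys. Rev. Lett., 69 (1992), pp.~96--99.
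\bibitem{PSLW} {\sc P. Poulin, H. Stark, T. C. Lubensky, and D. A. Weitz}, {\em Novel colloidal interactions in anisotropic fluids}, Science, 275 (1997), pp.~1770--1773.
\bibitem{RS} {\sc M. Reed and B. Simon}, {\em Methods of Modern Mathematical Physics II}, Academic Press, New York, 1975.
\bibitem{SU1} {\sc R. Schoen and K. Uhlenbeck}, {\em A regularity theory for harmonic maps}, J. Differential Geom., 17 (1982), pp.~307--335.
\bibitem{SU2} {\sc R. Schoen and K. Uhlenbeck}, {\em Boundary regularity and the Dirichlet problem for harmonic maps}, J. Differential Geom., 18 (1983), pp.~253--268.
\bibitem{Sim} {\sc L. Simon}, {\em Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math., 118 (1983), pp.~525--571.
\bibitem{Tan} {\sc H. Tanabe}, {\em Equations of Evolution}, Pitman, London, 1979.
\end{thebibliography}

\end{document}
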